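\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\vol}{\operatorname{vol}}

\title[Strongly irreducible two-dimensional subshifts of finite type]
{An embedding theorem for strongly irreducible two-dimensional subshifts of finite type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Strong irreducibility is the standard multidimensional substitute for topological mixing of a subshift of finite type (SFT). The known multidimensional versions of Krieger's embedding theorem need more: either a filling property of the target, or a map into the target given in advance. We show that in dimension two the missing ingredient is a finite group. Every strongly irreducible $\Z^2$-SFT $Y$ determines an extension $\Pi$ of $\Z^2$ by a finite group and a $\Pi$-valued cocycle, such that the associated finite cover of $Y$ has the finite extension property. An arbitrary subshift of smaller entropy embeds in $Y$ if and only if its points with a short period, which form a one-dimensional system, admit an embedding along which this cocycle extends. In particular, $Y$ contains every aperiodic subshift of smaller entropy if and only if it has an $n\times n$ periodic point for every large $n$.

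We also prove a version of Boyle's lower entropy factor theorem for all such targets. It follows from our results that a $\Z^2$-SFT is a factor of a full shift exactly when it is strongly irreducible and has a fixed point, and that for $\Z^2$-SFTs the uniform filling property, strong irreducibility, and being the support of a stationary finitely dependent process are equivalent.
\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

A \emph{map} between subshifts is a continuous function that commutes with the shift, and an \emph{embedding} is an injective map. For a $\Z^d$-subshift $X$ put
\[
X_{(N)}=\{x\in X:\ \sigma_v(x)=x\text{ for some }v\in\Z^d\text{ with }0<\|v\|_\infty\le N\}.
\]
We call $X$ \emph{aperiodic} if all these sets are empty. When $d=1$ they are finite, and the description of the subsystems of a mixing subshift of finite type (SFT) can be phrased as follows.

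\begin{theorem}[Krieger \cite{Kr}]
Let $Y$ be a mixing $\Z$-SFT. A $\Z$-subshift $X$ that is not conjugate to $Y$ embeds in $Y$ if and only if $h(X)<h(Y)$ and $X_{(N)}$ embeds in $Y$ for every $N$.
\end{theorem}

A $\Z$-SFT is mixing exactly when it is strongly irreducible, so one would like to describe the subsystems of a strongly irreducible $\Z^d$-SFT. The first results in this direction are due to Lightwood.

\begin{theorem}[Lightwood \cite{L1,L2}]\label{thm:lightwood}
Let $X$ be an aperiodic $\Z^2$-subshift and let $Y$ be a $\Z^2$-SFT with the uniform filling property and $h(X)<h(Y)$. If there is a map from $X$ to $Y$, then $X$ embeds in $Y$. Such a map exists if $Y$ is square-filling mixing.
\end{theorem}

Bland \cite{Bl} proved a version of the first statement over amenable groups, again assuming that a map is given. Bland and McGoff \cite{BM} produced the map when $Y$ has the finite extension property of \cite{BMP}. Meyerovitch \cite{Me} removed the aperiodicity assumption on $X$ for targets with the still stronger map extension property.

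Strong irreducibility alone does not provide a map. Consider the \emph{odd shift}, which consists of the labelings of the edges of $\Z^2$ by $0$ and $1$ with an odd sum around every unit square. It is a strongly irreducible SFT, it has no $n\times n$ periodic point for odd $n$, and as a consequence some aperiodic subshifts do not map into it.\footnote{By Theorem \ref{thm:lightwood} it is therefore not square-filling mixing. So strong irreducibility does not imply that property, contrary to a side remark in \cite{Me}.} In this paper we show that in dimension two every obstruction not coming from short periods is of this kind. Here is a consequence that needs no new definitions.

\begin{theorem}\label{thm:universal}
Let $Y$ be a strongly irreducible $\Z^2$-SFT with more than one point. Every aperiodic subshift $X$ with $h(X)<h(Y)$ embeds in $Y$ if and only if $Y$ has a point fixed by $n\Z^2$ for all large $n$.
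\end{theorem}

To state the general results, let $p:\Pi\to\Z^d$ be a surjective group homomorphism with finite kernel $K$. A \emph{$\Pi$-cocycle} on a subshift $X$ is a continuous function $c:\Z^d\times X\to\Pi$ with
\[
p(c(v,x))=v\qquad\text{and}\qquad c(u+v,x)=c(v,\sigma_u x)\,c(u,x).
\]
It defines a $|K|$-to-one cover $\tilde X\to X$ on which $\Pi$ acts. We call $c$ a \emph{filling cocycle} if $\tilde X$ has the finite extension property. Roughly, this means that a locally admissible pattern of any shape becomes globally admissible once a margin of fixed width is removed. Precise definitions are in Section \ref{sec:defs}.

\begin{theorem}[Structure theorem]\label{thm:structure}
For a nonempty $\Z^2$-subshift $Y$ the following are equivalent:
\begin{enumerate}
\item $Y$ is a strongly irreducible SFT.
\item $Y$ is an SFT with the uniform filling property.
\item $Y$ admits a filling cocycle.
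\end{enumerate}
The extension $\Pi\to\Z^2$ in \textup{(3)} is unique up to isomorphism, and the filling cocycle is unique up to this isomorphism and cohomology. Every extension of $\Z^2$ with finite kernel occurs.
\end{theorem}

For a map $\varphi:Z\to Y$ and a cocycle $c$ on $Y$, write $\varphi^*c(v,z)=c(v,\varphi(z))$. Our main result is the following embedding theorem.

\begin{theorem}\label{thm:main}
Let $Y$ be a nonempty strongly irreducible $\Z^2$-SFT with filling cocycle $c:\Z^2\times Y\to\Pi$. A nonempty $\Z^2$-subshift $X$ that is not conjugate to $Y$ embeds in $Y$ if and only if both of the following hold:
\begin{enumerate}
\item $h(X)<h(Y)$.
\item For every $N$ there is an embedding $\varphi:X_{(N)}\to Y$ such that $\varphi^*c$ extends to a $\Pi$-cocycle on $X$.
\end{enumerate}
It suffices to check \textup{(2)} for one $N\ge N_0(X,Y)$, and then $\varphi$ itself extends to an embedding of $X$.
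\end{theorem}

\begin{corollary}\label{cor:aperiodic}
With $Y$ as above, an aperiodic subshift $X$ with $h(X)<h(Y)$ embeds in $Y$ if and only if it admits a $\Pi$-cocycle.
\end{corollary}

The subshift $X_{(N)}$ is a finite union of one-dimensional systems, one for each period. Thus Theorem \ref{thm:main} lowers the dimension of the problem by one, as Krieger's theorem does. For targets with the map extension property, \cite{Me} expresses the remaining condition through entropies and conjugacies. For general strongly irreducible targets it contains the embedding problem for arbitrary, possibly reducible, $\Z$-SFTs (Example \ref{ex:onedim}), and we leave it in the form above.

The same method gives a counterpart of Boyle's lower entropy factor theorem \cite{Bo}. Earlier multidimensional versions require the target to have a safe symbol \cite{BPS}, a fixed point and the finite extension property \cite{BMP}, or the map extension property \cite{Me}.

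\begin{theorem}\label{thm:factor}
Let $Y$ and $c$ be as in Theorem \ref{thm:main}. There is $R=R(Y)$ such that the following hold for every block gluing $\Z^2$-subshift $X$ with $h(X)>h(Y)$.
\begin{enumerate}
\item If $X$ is an SFT, then $X$ factors onto $Y$ if and only if there is a map $\varphi:X_{(R)}\to Y$ such that $\varphi^*c$ extends to a $\Pi$-cocycle on $X$.
\item If $Y$ has a fixed point, then $X$ factors onto $Y$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:char}
Let $Y$ be a nonempty $\Z^2$-SFT.
\begin{enumerate}
\item $Y$ is a factor of a full shift if and only if it is strongly irreducible and has a fixed point.
\item $Y$ is the support of a stationary finitely dependent process if and only if it is strongly irreducible.
\end{enumerate}
\end{corollary}

Part (2) answers, for $\Z^2$-SFTs, a question of Chandgotia and Thorat \cite{CT}, who treated subshifts with the finite extension property. We also show that a strongly irreducible $\Z^2$-SFT is a factor of a contractible SFT exactly when $\Pi\to\Z^2$ splits (Theorem \ref{thm:split}). Poirier and Salo \cite{PS} asked about strongly irreducible SFTs that are not such factors, and the odd shift is one.

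The coding results hold in every dimension for targets that admit a filling cocycle, in particular for all targets with the finite extension property, and we prove them in that generality. The proof of the structure theorem is two-dimensional. It does not decide whether strongly irreducible $\Z^3$-SFTs have periodic points \cite[Problem 7.5]{Ho}.

\medskip
\textbf{Structure of the paper:} Section \ref{sec:defs} fixes notation. In Section \ref{sec:wires} we show that the line defects in a periodic background form a finite group, and use it to build a finite cover with the finite extension property. Section \ref{sec:cocycle} makes this cover equivariant. In Section \ref{sec:correct} we use a filling cocycle to turn approximate maps into maps. The embedding and factor theorems are proved in Sections \ref{sec:embed} and \ref{sec:factor}. Section \ref{sec:examples} contains examples and the remaining proofs.

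\medskip
\textbf{A remark on the origin of the methods:} Group-valued invariants of tilings go back to Conway and Lagarias \cite{CL}. They were developed for $\Z^2$-subshifts by Geller and Propp \cite{GP} and by Schmidt \cite{Sc}, and cocycles on strongly irreducible subshifts are studied in \cite{CT}. Such invariants give necessary conditions for filling a region. The point of Theorem \ref{thm:structure} is that one finite invariant is also sufficient. Cohomological examples related to the odd shift appear in \cite{PS}, and the use of tori to obstruct maps from aperiodic systems is familiar from \cite{GJKS}. We do not claim the example or this obstruction as new. The computation in Lemma \ref{lem:cross} resembles the calculus of double groupoids \cite{BS}. Lemma \ref{lem:correct} adapts an argument of \cite{BM}, Section \ref{sec:embed} uses truncated Voronoi cells as in \cite{Me}, following \cite{L1}, and Section \ref{sec:factor} follows the plan of \cite{Bo,Me}.

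\section{Notation and definitions}\label{sec:defs}

\subsection{Subshifts}
Throughout, $d\ge2$ and $(\sigma_vx)_u=x_{u+v}$. Distances are measured in the norm $\|\cdot\|=\|\cdot\|_\infty$ unless they are called Euclidean, and $B_r=\{v\in\Z^d:\|v\|\le r\}$. A set is \emph{$N$-separated} if its distinct points are at distance greater than $N$.

A \emph{pattern} is a function on a subset of $\Z^d$. It is \emph{admissible} for a set $\Omega$ of configurations if it is the restriction of an element of $\Omega$. We write $\cL_F(X)$ for the $X$-admissible patterns on $F$. A pattern $\mu$ on $F$ \emph{occurs} in $x$ at $v$ if $(\sigma_vx)|_F=\mu$. We use the formula $h(X)=\inf_F|F|^{-1}\log|\cL_F(X)|$, with $F$ ranging over the nonempty finite sets \cite{DFR}. Note that $X_{(N)}$ never has positive entropy.

A subshift $X$ is \emph{strongly irreducible} if there is $g$ such that any two admissible patterns whose domains are at distance greater than $g$ are jointly admissible. It has the \emph{uniform filling property} if this holds when one domain is a rectangle $Q$ and the other is the complement of $Q+B_g$. It is \emph{block gluing} if this holds when both domains are rectangles. Each property implies the next. In a block gluing subshift, any choice of admissible patterns on the cubes $(k+g)u+[0,k)^d$, $u\in\Z^d$, is jointly admissible, as one sees by gluing in one direction at a time. A proper subshift of a strongly irreducible subshift has strictly smaller entropy \cite{CC}.

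A \emph{local set} on $X$ is an assignment $x\mapsto U(x)\subseteq\Z^d$ given by a map $X\to\{0,1\}^{\Z^d}$.

\begin{lemma}[Krieger's marker lemma, see {\cite[Section 3]{Me}}]\label{lem:marker}
Let $U$ be a local set on $X$ with $U(x)=\emptyset$ for all $x\in X_{(N)}$. There is a local set $C$ such that $C(x)$ is $N$-separated and $C(x)\subseteq U(x)\subseteq C(x)+B_N$ for all $x\in X$.
\end{lemma}

\begin{lemma}\label{lem:S}
Let $X$ be block gluing and $0\le\eta<h(X)$. There are a subshift $S\subseteq X$ with $h(S)>\eta$, a point $x^*\in X$ and an integer $k$ such that $x^*$ is not $S$-admissible on any translate of $B_k$.
\end{lemma}

\begin{proof}
Fix $\eta<\eta'<h(X)$. For large $n$ choose a set of $\lceil e^{\eta' n^d}\rceil$ admissible patterns on $[0,n)^d$. Let $S$ consist of the points of $X$ in which one of these patterns occurs at every site of some coset of $(n+g)\Z^d$. By block gluing, $h(S)\to\eta'$ as $n\to\infty$. So for large $n$ we have $\eta<h(S)<h(X)$, and some $X$-admissible pattern on a cube is not $S$-admissible. Let $x^*$ be a point in which this pattern occurs at every site of a lattice.
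\end{proof}

\subsection{Covers and the finite extension property}
The following is the property of \cite{BMP}, stated without assuming shift invariance.

\begin{definition}
Let $A_v$, $v\in\Z^d$, be finite sets. A nonempty closed set $\Omega\subseteq\prod_vA_v$ has the \emph{finite extension property} (FEP) with radius $r\ge1$ if the following holds. Whenever $D\subseteq\Z^d$ and $q$ is a pattern on $D+B_r$ that is admissible on $v+B_r$ for each $v\in D$, the pattern $q|_D$ is admissible.
\end{definition}

Let $p:\Pi\to\Z^d$ be surjective with finite kernel $K$. A \emph{lifted configuration} over an alphabet $A$ is a pair $(x,f)$ with $x\in A^{\Z^d}$ and $f:\Z^d\to\Pi$ satisfying $p(f(v))=v$. It is an element of $\prod_v(A\times p^{-1}(v))$. The group $\Pi$ acts on lifted configurations, and likewise on lifted patterns, by
\[
\gamma\cdot(x,f)=\bigl(\sigma_{p(\gamma)}x,\ v\mapsto f(v+p(\gamma))\gamma^{-1}\bigr).
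\]
Given a $\Pi$-cocycle $c$ on $X$, put
\[
\tilde X=\{(x,f):\ x\in X,\ f(u+v)=c(v,\sigma_ux)f(u)\text{ for all }u,v\}.
\]
Here $f$ is determined by $f(0)\in K$, which is arbitrary. The set $\tilde X$ is $\Pi$-invariant, and $K$ acts freely on it with quotient $X$. We say that $c$ is a \emph{filling cocycle} if $\tilde X$ has the FEP. Two $\Pi$-cocycles are \emph{cohomologous} if $c'(v,x)=\kappa(\sigma_vx)c(v,x)\kappa(x)^{-1}$ for a continuous $\kappa:X\to K$.

\begin{lemma}\label{lem:easy}
A subshift $Y$ with a filling cocycle is a strongly irreducible SFT.
\end{lemma}

\begin{proof}
If $E$ and $F$ are at distance greater than $2r$, then $E+B_r$ and $F+B_r$ are disjoint. Put lifts of two given points on these sets and apply the FEP with $D=E\cup F$. This proves strong irreducibility.

Choose $s$ such that each $c(e_i,y)$ depends only on $y|_{B_s}$. Let $y$ be a configuration that is $Y$-admissible on every translate of $B_{s+r+2}$. The equations $f(u+e_i)=c(e_i,\sigma_uy)f(u)$ make sense and are consistent around every unit square, so they have a solution $f$ with $f(0)=1$. The pair $(y,f)$ is $\tilde Y$-admissible on every translate of $B_r$. The FEP with $D=\Z^d$ gives $y\in Y$.
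\end{proof}

\section{The finite group of wires}\label{sec:wires}

In this section and the next, $d=2$. We first construct a cover without regard to equivariance.

\begin{definition}
A \emph{local cover} of a subshift $Y$ is a set $\hat Y\subseteq Y\times\prod_vF_v$, with each $F_v$ finite and nonempty, such that:
\begin{enumerate}
\item For all $y\in Y$, $v\in\Z^2$ and $k\in F_v$ there is exactly one $\psi$ with $(y,\psi)\in\hat Y$ and $\psi(v)=k$.
\item There is a constant $\rho$ such that, when $\|v-v'\|=1$, the value $\psi(v')$ is determined by $v$, $v'$, $\psi(v)$ and $y|_{v+B_\rho}$.
\end{enumerate}
\end{definition}

A local cover is a closed set. For any $\Pi$-cocycle on $Y$, the set $\tilde Y$ is a local cover.

\begin{proposition}\label{prop:cover}
A nonempty $\Z^2$-SFT $Y$ with the uniform filling property has a local cover with the FEP.
\end{proposition}

\subsection{Normalization}
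The subshift $Y$ has a point with finite orbit \cite{L1}. Indeed, some point carries the same pattern on two disjoint, wide horizontal strips. Repeating the part between them gives a point with a vertical period. The points with this period form a nonempty $\Z$-SFT, which has a periodic point.

Cut $\Z^2$ into disjoint $n\times n$ blocks, where $n$ is large and $n\Z^2$ fixes this point, and regard the blocks as symbols. A local cover with the FEP of the resulting subshift gives one of $Y$, by giving each site the label of its block. So we may assume that $Y\subseteq A^{\Z^2}$ satisfies the following.
\begin{itemize}
\item[(N1)] A configuration is in $Y$ if all its $2\times2$ blocks are admissible.
\item[(N2)] There is a \emph{blank} symbol whose constant configuration $0$ is in $Y$.
\item[(N3)] For any $y,y'\in Y$ and any rectangle $Q$, some point of $Y$ equals $y$ on $Q$ and $y'$ outside $Q+B_1$.
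\end{itemize}
The \emph{support} of a configuration is its set of non-blank sites. By (N1), three operations produce points of $Y$. Two points that agree on a column can be \emph{spliced} there. If two columns of a point are equal, the part between them can be \emph{repeated} periodically. Two points $x,x'$ whose supports are at distance at least $2$ can be superposed, and we denote the result by $x+x'$. The first two operations also apply to rows.

\subsection{Wires}
A (horizontal) \emph{wire} is a horizontally periodic point of $Y$ supported in a horizontal strip. A \emph{junction} from a wire $x$ to a wire $x'$ is a point of $Y$, supported in a horizontal strip, that equals $x$ on a left half-plane and $x'$ on a right half-plane. We write $x\to x'$ if there is one. This relation is transitive, because two junctions can be translated far apart by common periods of the wires involved and then spliced.

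Call $x$ and $x'$ \emph{equivalent} if $x\to x'$ and $x'\to x$, and let $G$ be the set of equivalence classes. Wires that agree on a column are equivalent. Vertical wires and their set of classes $G'$ are defined by exchanging the coordinates.

\begin{lemma}\label{lem:finite}
The set $G$ is finite.
\end{lemma}

\begin{proof}
Let $x$ be a wire supported in the rows $|j|<m$. By (N3) there is $z\in Y$ that is blank on $Q=[0,|A|^2]\times[-m+1,m-1]$ and equals $x$ outside $Q+B_1$. In the columns $0,\dots,|A|^2$ it is supported in the two rows $\pm m$, so two of these columns are equal. Repeating the part between them gives a wire $x'$ supported in the rows $\pm m$. Splicing $z$ with $x'$ in either order shows that $x$ and $x'$ are equivalent. The class of $x'$ is determined by its column $0$. So the wires supported in $|j|<m$ fall into at most $|A|^2$ classes, and this bound does not depend on $m$.
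\end{proof}

Translations permute the finite sets $G$ and $G'$. Fix $\nu\ge1$ such that $\nu\Z^2$ acts trivially on both, and write $x^t$ for the wire $x$ moved up by $t$.

Given wires $x_1,\dots,x_k$, consider $x_1^{t_1}+\dots+x_k^{t_k}$ with $t_1<\dots<t_k$ in $\nu\Z$. Once the gaps $t_{i+1}-t_i$ exceed a constant depending on the wires, the class of this sum does not depend on the $t_i$. Indeed, there is then room to insert fixed junctions between $x_i$ and $x_i^\nu$ without touching the other summands, so we can change one $t_i$ at a time. For the same reason this class depends only on the classes of the $x_i$. We obtain an associative product on $G$, read from bottom to top, with identity $1=[0]$. The product on $G'$ is read from left to right.

\begin{lemma}\label{lem:group}
$G$ is a group, and $x\to x'$ implies $[x]=[x']$.
\end{lemma}

\begin{proof}
Fix a finite set $\mathcal S$ of wires supported in row $0$, such that every wire supported in row $0$ agrees at the origin with a member of $\mathcal S$. Let $x$ be a wire. Choose $t\in\nu\Z$ so large that $x$ is supported in the rows $|j|\le t-2$ and $a^{-t}+x+b^t$ represents $[a][x][b]$ for all $a,b\in\mathcal S$.

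By (N3) there is $z\in Y$ that equals $x$ on $Q=[0,L]\times[-t+1,t-1]$ and is blank outside $Q+B_1$. For large $L$, two of its columns in $[0,L]$ are equal and lie a multiple of the period of $x$ apart. Repeating the part between them gives a wire $a_1^{-t}+x+b_1^t$. Here $a_1$ and $b_1$ are wires supported in row $0$, because the rows $\pm(t-1)$ are blank. Splicing with $z$ shows that this wire is equivalent to $0$. It also agrees on column $0$ with $a^{-t}+x+b^t$ for some $a,b\in\mathcal S$. Hence $[a][x][b]=1$. In a finite monoid this makes $[x]$ invertible.

The relation $\to$ induces a partial order on $G$ that is invariant under multiplication. If $1\to g$, then $g\to g^2\to\dots\to1$, since $g$ has finite order, and so $g=1$. The order is therefore trivial.
\end{proof}

\subsection{Crosses}
A \emph{cross} is a point of $Y$ that equals a horizontal wire on some left half-plane, a horizontal wire on some right half-plane, a vertical wire on some lower half-plane, and a vertical wire on some upper half-plane. These four wires are its \emph{arms}. Their classes form its \emph{type} $(w,e,s,n)\in G^2\times G'^2$, listed as west, east, south, north. Let $T$ be the set of all types of crosses.

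\begin{lemma}\label{lem:cross}
The groups $G$ and $G'$ can be identified so that
\[T=\{(w,e,s,n)\in G^4:\ wn=se\}.\]
\end{lemma}

\begin{proof}
We record four properties of $T$.

(a) Types can be composed. If the east class of one cross is the west class of another, move the crosses far apart horizontally, by multiples of $\nu$ and of the periods of their arms, and connect them by a junction. The same can be done vertically. So $T$ is closed under the operations
\begin{align*}
(w,m,s,n)\circ(m,e,s',n')&=(w,e,ss',nn'),\\
(w,e,s,m)\bullet(w',e',m,n)&=(ww',ee',s,n).
\end{align*}

(b) A wire is a cross, so $T$ contains $H_g=(g,g,1,1)$ and $V_h=(1,1,h,h)$ for all $g\in G$ and $h\in G'$.

(c) If $(w,e,1,1)\in T$, then $w=e$. Indeed, the two vertical arms can be ended by junctions with $0$. This leaves a junction between the horizontal arms, and Lemma \ref{lem:group} applies. Similarly, $(1,1,s,n)\in T$ implies $s=n$.

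(d) For each $g\in G$ there is a type of the form $(g,1,s,n)$. To see this, let $g=[x]$, insert the blank rectangles $[1,L]\times[-L,L]$ into $x$ by (N3), and take a limit. We get a point that equals $x$ to the left of column $0$ and is blank to its right. Outside the strip of $x$ it is supported in column $0$. So it has two equal rows above the strip and two equal rows below it, and it can be continued periodically upwards and downwards to a cross. Similarly, for each $h\in G'$ there is a type of the form $(w,e,h,1)$.

Let $\Delta=\{(g,h):(g,1,h,1)\in T\}$. It is a subgroup of the finite group $G\times G'$, because
\[
\bigl((g,1,h,1)\circ V_{h'}\bigr)\bullet(g',1,h',1)=(gg',1,hh',1).
\]
By (c) it meets each factor trivially. By (d) it projects onto each factor, because
\[
(g,1,s,n)\circ V_{n^{-1}}=(g,1,sn^{-1},1),\qquad (w,e,h,1)\bullet H_{e^{-1}}=(we^{-1},1,h,1).
\]
So $\Delta$ is the graph of an isomorphism, by which we identify $G'$ with $G$.

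Now $T$ contains the corners $P_g=(g,1,g,1)$ and $Q_g=H_g\bullet(P_{g^{-1}}\circ V_g)=(1,g,1,g)$. If $wn=se$, then
\[(w,e,s,n)=P_w\circ V_{w^{-1}s}\circ Q_e\in T.\]
Conversely, if $(w,e,s,n)\in T$, then $T$ contains $Q_w\circ(w,e,s,n)\circ P_e=(1,1,se,wn)$, so $wn=se$ by (c).
\end{proof}

\subsection{Proof of Proposition \ref{prop:cover}}
We erase the inside of every square of a coarse grid, and read elements of $G$ from the network of wires that remains.

\emph{Constants.} Fix one cross of each type. Let $\cW$ be the finite set consisting of their arms and of all wires that are supported within distance $1$ of a coordinate axis and have period at most $|A|^3$. Fix a junction for each ordered pair of equivalent wires in $\cW$. Choose $\rho\ge|A|^3+3$ such that all these wires, junctions and crosses are supported within distance $\rho$ of the corresponding axes, and the junctions and crosses equal their wires on the half-planes at distance $\rho$ from the origin. Finally choose $\ell>10\rho+|A|^{2\rho+1}$ such that $\ell/2$ is a multiple of $\nu$ and of the periods of all wires in $\cW$. The words \emph{vertex}, \emph{edge} and \emph{square} refer to the grid with squares $a+[0,\ell]^2$, $a\in\ell\Z^2$.

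\emph{Labels and potentials.} Call $y\in Y$ \emph{thin} if it is supported within distance $\rho$ of the grid lines. The \emph{band} of the edge from $a$ to $a+\ell e_1$ is $a+[\rho+1,\ell-\rho-1]\times[-\rho,\rho]$. In a thin point, two columns of the band are equal, and repeating the part of the band between them gives a wire. For two such wires the band supplies a junction in one of the two directions, so by Lemma \ref{lem:group} they have the same class. We call this class the \emph{label} of the edge. Vertical edges are treated in the same way.

Continuing the four bands at a vertex periodically gives a cross. By Lemma \ref{lem:cross}, the four labels satisfy $wn=se$. Hence a thin point has a \emph{potential}: a function $\psi$ from squares to $G$ that is multiplied on the right by the label whenever an edge is crossed upwards or to the right. It is unique up to left multiplication by a constant.

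\emph{The cover.} By (N3), we can choose for each admissible pattern $q$ on $[0,\ell]^2$ an admissible pattern $q^\circ$ that agrees with $q$ on the boundary and is blank on $[2,\ell-2]^2$. Making this replacement in every square turns $y\in Y$ into a thin point $y^\circ\in Y$. Let $\hat Y$ be the set of pairs $(y,\psi)$ where $\psi$ is a potential of $y^\circ$. We regard $\psi$ as a function on $\Z^2$ that is constant on the sets $a+[0,\ell)^2$. Then $\hat Y$ is a local cover.

\emph{The FEP.} Let $(q,\psi)$ be a pattern on $D+B_{2\ell}$ that is $\hat Y$-admissible on $v+B_{2\ell}$ for each $v\in D$. Call a square \emph{inner} if it meets $D$, and call a vertex \emph{old} if it is a corner of an inner square. The four squares around an old vertex lie in one set $v+B_{2\ell}$ with $v\in D$. So $q^\circ$ and $\psi$ are defined on them, and $\psi$ is compatible with the labels of $q^\circ$ on the four edges at this vertex. Give $\psi$ the value $1$ on every square without an old corner. The increments of $\psi$ now assign an element $\lambda\in G$ to every edge, and $wn=se$ holds at every vertex.

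We build a thin point $y'$ with labels $\lambda$.
\begin{itemize}
\item Keep $q^\circ$ within distance $2$ of the old vertices, and along each edge with two old endpoints.
\item Along any other edge leaving an old vertex, $q^\circ$ has two equal cross-sections at distances between $2$ and $|A|^3+2$ from that vertex. Keep $q^\circ$ up to them, and continue periodically. This gives an arm in $\cW$. Its class is the value of $\lambda$ on the edge, because $q^\circ$ supplies a junction between it and a wire defining the label.
\item At each vertex that is not old, place the fixed cross whose type is given by $\lambda$. It exists by Lemma \ref{lem:cross}.
\item On each edge that does not have two old endpoints, two equivalent wires of $\cW$ now run towards each other. Connect them by their fixed junction, centered at the midpoint of the edge.
\end{itemize}
All other sites are blank. By (N1) and the choice of $\ell$, the result is a thin point $y'\in Y$. It has potential $\psi$, and it agrees with $q^\circ$ on the inner squares.

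Replace $q^\circ$ by $q$ in each inner square. This gives $y\in Y$ with $y|_D=q|_D$. The thin points $y^\circ$ and $y'$ differ only in the interiors of squares that are not inner. Changing the interior of one square changes only the labels of its four sides, so it leaves the potential on all other squares unchanged. The ratio of the potentials of two squares can be computed from finitely many squares, so finitely many such changes show that this ratio is the same in $y^\circ$ and $y'$ for any two inner squares. Thus $y^\circ$ has a potential that agrees with $\psi$ on the inner squares, and $(q,\psi)|_D$ is $\hat Y$-admissible. \qed

\section{From local covers to cocycles}\label{sec:cocycle}

The cover just constructed depends on a grid. We now show that the FEP forces it to be unique, so that all translations lift to it.

Let $\hat Y$ and $\hat Y'$ be local covers of $Y$. A \emph{morphism over $u\in\Z^2$} is a function $\hat Y\to\hat Y'$ of the form $(y,\psi)\mapsto(\sigma_uy,\psi')$ such that, for some $s$, each value $\psi'(v)$ is determined by $v$ and the restriction of $(y,\psi)$ to $v+u+B_s$. We call $s$ its \emph{range}.

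\begin{lemma}\label{lem:lift}
Suppose that $\hat Y$ has the FEP. Let $\hat y^0\in\hat Y$ lie over $y^0$, and let $\hat y'\in\hat Y'$ lie over $\sigma_uy^0$. There is exactly one morphism $\Theta$ over $u$ with $\Theta(\hat y^0)=\hat y'$. Its range is bounded in terms of $\hat Y$ and $\hat Y'$ alone.
\end{lemma}

\begin{proof}
Let $r$ be the FEP radius of $\hat Y$, and let $\rho$ be the constant of $\hat Y'$. Translating $\hat Y'$ does not change $\rho$, so we may assume $u=0$. Let $\mathcal H$ be the set of points of $\hat Y$ that differ from $\hat y^0$ at finitely many sites. It is dense by the FEP. If $(y,\psi)\in\mathcal H$, then exactly one point of $\hat Y'$ over $y$ agrees with $\hat y'$ outside a finite set, because the complement of a large square is connected. This point must be $\Theta(y,\psi)$. Uniqueness follows by continuity.

For existence, define $\Theta$ on $\mathcal H$ in this way. It suffices to show that if $\hat y^1,\hat y^2\in\mathcal H$ agree on $v+B_{\rho+r}$, then their images agree at $v$. The resulting local rule then extends $\Theta$ to the closure $\hat Y$.

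Let $L_1$ and $L_2$ be the rays going left and right from $v$, and put $D_i=L_i+B_\rho$. The sets $D_1+B_r$ and $D_2+B_r$ meet in $v+B_{\rho+r}$. Let $D_0$ be a cofinite set such that $\hat y^0,\hat y^1,\hat y^2$ agree on $D_0+B_r$. By the FEP there is $\hat y^3\in\hat Y$ that equals $\hat y^i$ on $D_i$ for $i=0,1,2$, and it lies in $\mathcal H$. For $i=1,2$, the points $\Theta(\hat y^3)$ and $\Theta(\hat y^i)$ agree far out on $L_i$, and their projections to $Y$ agree on $L_i+B_\rho$. So they agree on all of $L_i$, and in particular at $v$.
\end{proof}

\begin{proposition}\label{prop:cocycle}
If $Y$ has a local cover $\hat Y$ with the FEP, then it has a filling cocycle, which is unique in the sense of Theorem \ref{thm:structure}.
\end{proposition}

\begin{proof}
Let $\Pi$ be the set of pairs $(u,\Theta)$, where $\Theta:\hat Y\to\hat Y$ is a morphism over $u$, and put $p(u,\Theta)=u$. By Lemma \ref{lem:lift}, exactly one element of $p^{-1}(u)$ takes a given point over $y$ to a given point over $\sigma_uy$. Hence $\Pi$ is a group under composition, and $p$ is a surjective homomorphism with finite kernel. All elements of $\Pi$ have range at most some $s$.

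Fix $k_0\in F_0$, and let $\iota(y)$ be the point over $y$ with $\psi(0)=k_0$. For $\hat y$ over $y$, let $f_{\hat y}(v)$ be the element of $p^{-1}(v)$ that takes $\hat y$ to $\iota(\sigma_vy)$. Put $c(v,y)=f_{\iota(y)}(v)$. By uniqueness,
\[f_{\hat y}(u+v)=c(v,\sigma_uy)f_{\hat y}(u).\]
The element $f_{\hat y}(v)$ is the only $\gamma\in p^{-1}(v)$ for which $\gamma\hat y$ has label $k_0$ at the origin, so it is determined by $\hat y|_{v+B_s}$. Thus $c$ is a continuous $\Pi$-cocycle, and $\Psi(\hat y)=(y,f_{\hat y})$ is an equivariant bijection $\hat Y\to\tilde Y$. Since $\hat y=f_{\hat y}(v)^{-1}\iota(\sigma_vy)$, the value of $\hat y$ at $v$ is determined by $f_{\hat y}(v)$ and the pattern of $y$ within a bounded distance of $v$.

So $\Psi$ and $\Psi^{-1}$ both have range at most some $t$. It follows that $\tilde Y$ has the FEP with radius $r+2t$: apply the local rule of $\Psi^{-1}$ to a given pattern, use the FEP of $\hat Y$ on $D+B_t$, and apply $\Psi$.

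Let $c'$ be another filling cocycle, with group $\Pi'$ and cover $\tilde Y'$. Lemma \ref{lem:lift} gives mutually inverse morphisms over $0$ between $\tilde Y'$ and $\hat Y$. It also shows that the morphisms of $\tilde Y'$ over $u$ are exactly the elements of $\Pi'$ over $u$. This identifies $\Pi'$ with $\Pi$ over $\Z^2$, and gives an equivariant homeomorphism $\tilde Y\to\tilde Y'$ over $Y$. Such a homeomorphism has the form $(y,f)\mapsto(y,\ v\mapsto\kappa(\sigma_vy)f(v))$ for a continuous $\kappa:Y\to K$. So $c$ and $c'$ are cohomologous.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:structure}]
The implication (1)$\Rightarrow$(2) is immediate. Propositions \ref{prop:cover} and \ref{prop:cocycle} give (2)$\Rightarrow$(3) and uniqueness, and Lemma \ref{lem:easy} gives (3)$\Rightarrow$(1).

Given $p:\Pi\to\Z^2$, let $Y_\Pi$ be the subshift over $p^{-1}(e_1)\times p^{-1}(e_2)$ defined by
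\begin{equation}\label{eq:YPi}
Y_\Pi=\{(\alpha,\beta):\ \beta_{v+e_1}\alpha_v=\alpha_{v+e_2}\beta_v\text{ for all }v\in\Z^2\}.
\end{equation}
It has a $\Pi$-cocycle with $c(e_1,\cdot)=\alpha_0$ and $c(e_2,\cdot)=\beta_0$. Every function $f$ with $p(f(v))=v$ defines a point of the cover, by $\alpha_v=f(v+e_1)f(v)^{-1}$ and $\beta_v=f(v+e_2)f(v)^{-1}$. Since a partial function $f$ can be extended arbitrarily, the cover has the FEP with radius $1$.
\end{proof}

The odd shift is $Y_\Pi$ for the extension in which lifts of $e_1$ and $e_2$ have a commutator generating $K=\Z/2\Z$.

\section{Correcting and extending maps}\label{sec:correct}

In Sections \ref{sec:correct}--\ref{sec:factor} the dimension $d\ge2$ is arbitrary, and $Y\subseteq A^{\Z^d}$ has a filling cocycle $c:\Z^d\times Y\to\Pi$ with FEP radius $r$.

Let $X$ be a subshift with a $\Pi$-cocycle. A \emph{draft} on $X$ is a continuous $\Pi$-equivariant function $q$ from $\tilde X$ to the lifted configurations over $A$. Drafts are exactly the functions of the form
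\[
q(x,f)_v=\bigl(\alpha(\sigma_vx),\ \kappa(\sigma_vx)f(v)\bigr)
\]
with $(\alpha,\kappa):X\to A\times K$ continuous. In particular, a draft on a subshift of $X$ always extends to a draft on $X$. A draft with values in $\tilde Y$ descends to a map $X\to Y$.

\begin{lemma}\label{lem:correct}
There is $R=R(Y)$ with the following property. Let $q$ be a draft on $X$ such that $q(x,f)\in\tilde Y$ whenever $x\in X_{(R)}$. Then there is a draft $\tilde\pi$ with values in $\tilde Y$ such that $\tilde\pi(\xi)_v=q(\xi)_v$ whenever $q(\xi)$ is $\tilde Y$-admissible on $v+B_R$.
\end{lemma}

\begin{proof}
Put $m=14^d$, $n=mr$ and $R=7n$. Call $v$ \emph{good} for a lifted configuration if the configuration is $\tilde Y$-admissible on $v+B_r$. The set $U(x)$ of sites that are not good for $q(x,f)$ does not depend on $f$. It is a local set, and it is empty on $X_{(R)}$. By Lemma \ref{lem:marker} there is an $n$-separated local set $C$ with $C\subseteq U\subseteq C+B_n$.

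Apply Lemma \ref{lem:marker} with $N=7n$ to $C$ to get $C_1$, then to $C\setminus C_1$ to get $C_2$, and so on. A point of $C$ outside $C_1\cup\dots\cup C_m$ would have $m$ other points of $C$ within distance $7n$. But a translate of $B_{7n}$ contains at most $14^d$ points of $C$. Hence $C=C_1\cup\dots\cup C_m$.

We define drafts $q_0=q,q_1,\dots,q_m$. Let $\xi=(x,f)$, and let $D$ be the set of good sites of $q_{i-1}(\xi)$. The boxes $W_a=a+B_{3n}$ with $a\in C_i(x)$ are disjoint. For each of them the FEP gives a point of $\tilde Y$ that agrees with $q_{i-1}(\xi)$ on $D\cap W_a$. Overwrite $W_a$ with this point, and call the result $q_i(\xi)$. To make the choice continuous and equivariant, apply $f(a)$ to the finite lifted pattern, extend it by a rule fixed in advance, and apply $f(a)^{-1}$.

Nothing is changed on $D$. So $v$ is good for $q_i(\xi)$ if $v+B_r\subseteq D$, and also if $v+B_r\subseteq W_a$ for some $a\in C_i(x)$. By induction, $v$ is good for $q_m(\xi)$ if $v+B_n$ misses $U(x)$, or if $v+B_n\subseteq W_a$ for some $a\in C(x)$. One of these always holds, since $U\subseteq C+B_n$. Thus $\tilde\pi=q_m$ has values in $\tilde Y$. It differs from $q$ only within distance $3n$ of $U(x)$, and $3n+r\le R$.
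\end{proof}

From now on $R$ denotes this constant.

\begin{theorem}\label{thm:extend}
Let $X_{(R)}\subseteq Z\subseteq X$ be subshifts, with $Z$ possibly empty. A map $\varphi:Z\to Y$ extends to a map $X\to Y$ if and only if $\varphi^*c$ extends to a $\Pi$-cocycle on $X$.
\end{theorem}

\begin{proof}
If $\pi$ extends $\varphi$, then $\pi^*c$ extends $\varphi^*c$. Conversely, given an extension of $\varphi^*c$, the function $(z,f)\mapsto(\varphi(z),f)$ is a draft on $Z$ with values in $\tilde Y$. Extend it to a draft on $X$ and apply Lemma \ref{lem:correct}.
\end{proof}

\section{Proof of the embedding theorem}\label{sec:embed}

The conditions in Theorem \ref{thm:main} are necessary. A proper subshift of $Y$ has smaller entropy, and an embedding $\pi$ restricts to $X_{(N)}$ and provides the cocycle $\pi^*c$. Sufficiency follows from Theorem \ref{thm:structure} and the next result.

\begin{theorem}\label{thm:embed}
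Let $Y$ be a $\Z^d$-subshift with a filling cocycle $c$, and let $X$ be a nonempty subshift with $h(X)<h(Y)$. There is $N_0$ such that for $N\ge N_0$ the following holds. If $\varphi:X_{(N)}\to Y$ is an embedding and $\varphi^*c$ extends to a $\Pi$-cocycle $b$ on $X$, then $\varphi$ extends to an embedding of $X$ in $Y$.
\end{theorem}

\begin{proof}
Near the places where $x$ does not look like a point of $X_{(N)}$, we encode it in Voronoi cells, and elsewhere we use $\varphi$. One marker pattern signals the centers of the cells. It may also occur in the image of $\varphi$, but there it repeats at short distance. A second marker pattern signals the border between the two regimes.

\smallskip
\emph{Step 1: marker patterns.}
Lemma \ref{lem:S} gives a subshift $S\subseteq Y$ with $h(S)>h(X)$, a point $y^*\in Y$ and an integer $k$ such that $y^*$ is not $S$-admissible on any translate of $B_k$. Put $t=k+R$ and $s=2t+R$. Since $h(Y)>0$, there are $y^1\in Y\setminus Y_{(s)}$ and $y^0\in Y\setminus\{\sigma_uy^1:u\in B_s\}$.

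Let $m\ge10\cdot3^{d+1}(2t+1)$ be a large multiple of $20$. By strong irreducibility there are $z^0,z^1\in Y$ such that $z^i$ equals $y^i$ on $B_{m/4}$ and $y^*$ outside $B_{m/2}$. Put $\mu^i=z^i|_{B_m}$. If $m$ is large enough, then in any configuration:
\begin{itemize}
\item[(M1)] If $\mu^1$ occurs at $a$ and $\mu^i$ occurs at $v\in a+B_s$, then $i=1$ and $v=a$.
\item[(M2)] If $\mu^i$ occurs at $v$, then the configuration is not $S$-admissible on any translate of $B_k$ inside the \emph{shell} $v+(B_m\setminus B_{m/2})$.
\end{itemize}

\smallskip
\emph{Step 2: constants.}
Choose $0<\delta<1/4$ with
\begin{equation}\label{eq:delta}
(1+2\delta)^d\,(h(X)+\delta)<\bigl((1-3\delta)^d-\delta\bigr)\,h(S),
\end{equation}
and choose $j$ with $\log|\cL_{[0,j)^d}(X)|\le(h(X)+\delta)j^d$. Covering a finite set $F$ by cubes of the grid $j\Z^d$ gives
\begin{equation}\label{eq:count}
\log|\cL_F(X)|\le(h(X)+\delta)\vol\bigl(F+[-j,j]^d\bigr).
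\end{equation}
Put $N_0=10d(m+j)/\delta$.

Let $N$, $\varphi$ and $b$ be as in the statement, and write $Z=X_{(N)}$. Choose $L\ge2N$ such that each $b(e_i,x)$ is determined by $x|_{B_L}$ and, for $z\in Z$, the pattern $z|_{B_L}$ determines $\varphi(z)_0$ and the pattern $\varphi(z)|_{B_L}$ determines $z_0$. Extend $\varphi$ to a sliding block code $\Phi:X\to A^{\Z^d}$ of radius $L$. Finally choose $M\ge20dN$ with
\begin{equation}\label{eq:M}
(1+\delta)(M-6dN)\ge M+3dL.
\end{equation}

\smallskip
\emph{Step 3: centers, zone and guards.}
Call $v$ \emph{singular} for $x$ if $x$ is not $Z$-admissible on $v+B_{3L}$. Points of $Z$ have no singular sites. Lemma \ref{lem:marker} gives an $N$-separated local set $P=P(x)$ of singular sites, the \emph{centers}, such that every singular site is within distance $N$ of $P$.

A nonempty $N$-separated set has no period in $B_N\setminus\{0\}$. So we can apply Lemma \ref{lem:marker}, on the subshift of all the sets $P(x)$, to the sites at Euclidean distance at most $M$ from $P$. We get an $N$-separated set $C$ of such sites, \emph{determined by $P$}, such that the \emph{zone} $E=C+B_N$ contains all such sites. In particular $E$ contains all singular sites. Call $a\in C$ a \emph{guard} if $a+B_{5N}\not\subseteq E$. Guards are at Euclidean distance greater than $M-5dN$ from $P$.

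For $a\in P$ let $V_a\subseteq\mathbb R^d$ be the intersection of the closed Euclidean Voronoi cell of $a$ in $P$ with the closed Euclidean ball of radius $M-6dN$ about $a$. Write $\theta V_a$ for its dilation by $\theta\ge0$ about $a$. The set $V_a$ is convex and contains the Euclidean ball of radius $N/2$ about $a$. By the choice of $N_0$,
\begin{equation}\label{eq:convex}
\theta V_a+[-4m-j,\,4m+j]^d\subseteq\operatorname{int}\bigl((\theta+\delta)V_a\bigr).
\end{equation}
Put
\[
I_a=(1-\delta)V_a,\qquad J_a=\bigl(\Z^d\cap(1-2\delta)V_a\bigr)\setminus(a+B_{2m}),\qquad O_a=\Z^d\cap(1+\delta)V_a.
\]
By \eqref{eq:convex}, the sets $I_a+[-4m,4m]^d$ are disjoint, and $I_a$ contains $a+B_{4m}$ and $J_a+B_R$. By \eqref{eq:M}, the sets $O_a$ cover all sites at Euclidean distance at most $M+3dL$ from $P$.

Again by \eqref{eq:convex}, we have $|J_a|\ge((1-3\delta)^d-\delta)\vol(V_a)$ and $O_a+[-j,j]^d\subseteq(1+2\delta)V_a$. Since $\log|\cL_{J_a}(S)|\ge h(S)|J_a|$, the inequalities \eqref{eq:delta} and \eqref{eq:count} give
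\[|\cL_{O_a}(X)|\le|\cL_{J_a}(S)|.\]
There are finitely many pairs $(O,J)=(O_a-a,J_a-a)$. For each of them fix a function $\cL_O(X)\to S$ that sends distinct patterns to points that differ on $J$. Let $\omega^a\in S$ be the image of $(\sigma_ax)|_{O_a-a}$. Also fix a point $\omega^*\in S$.

\smallskip
\emph{Step 4: the map.}
Let $(x,f)\in\tilde X$. For $y\in Y$ and $a\in\Z^d$ write $\langle y\rangle_a=f(a)^{-1}\cdot(y,c(\cdot,y))$. This is a point of $\tilde Y$ over $\sigma_{-a}y$. Define $q(x,f)$ at a site $v$ by the first rule that applies:
\begin{enumerate}
\item[(i)] If $v\in a+B_{m+R}$ for a center $a$, use $\langle z^1\rangle_a$. If this holds for a guard $a$, use $\langle z^0\rangle_a$.
\item[(ii)] If $v\in I_a$ for a center $a$, use $\langle\omega^a\rangle_a$.
\item[(iii)] If $v\in E$, use $\langle\omega^*\rangle_a$, where $a$ is the lexicographically least point of $C\cap(v+B_N)$.
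\item[(iv)] Otherwise, use $(\Phi(x)_v,f(v))$.
\end{enumerate}
The boxes in (i) are disjoint, and those of the guards miss every $V_a$. The function $q$ is a draft. If $x\in Z$, then the zone is empty and $q(x,f)=(\varphi(x),f)\in\tilde Y$. Since $N\ge R$, Lemma \ref{lem:correct} gives a map $\pi:X\to Y$ that extends $\varphi$.

Put $y=\pi(x)$. Lemma \ref{lem:correct} also gives the following.
\begin{itemize}
\item[(P1)] In $y$, the pattern $\mu^1$ occurs at each center and $\mu^0$ occurs at each guard. Moreover $y=\sigma_{-a}\omega^a$ on $J_a$.
\item[(P2)] If $q(x,f)$ agrees on $v+B_t$ with a lift of one point of $S$, then $y$ is $S$-admissible on $v+B_k$.
\item[(P3)] If $R\le n\le2L$ and $v+B_n$ misses $E$, then there is $z\in Z$ with $z_v=x_v$ and $y=\varphi(z)$ on $v+B_{n-R}$.
\end{itemize}
For (P3), note that $v$ is not singular, so $x$ agrees with some $z\in Z$ on $v+B_{3L}$. On $v+B_{2L}$ we then have $\Phi(x)=\varphi(z)$, and $f$ agrees there with a lift of $z$. So $q(x,f)$ agrees with a lift of $\varphi(z)$ on $v+B_n$.

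\smallskip
\emph{Step 5: no false markers inside the zone.}
Suppose that $v+B_m\subseteq E$, that no guard is within distance $N$ of $v$, and that $\mu^i$ occurs in $y$ at $v$. We claim that $i=1$ and $v\in P$. If a center is within distance $s$ of $v$, this is (M1). Otherwise we find a translate of $B_t$ in the shell of $v$ on which $q(x,f)$ agrees with a lift of one point of $S$. This contradicts (P2) and (M2).

Suppose first that $s<\|v-a\|\le3m$ for a center $a$, say $v_1-a_1>s$. The box $v+(m-t)e_1+B_t$ lies in the shell and in $a+B_{4m}\subseteq I_a$, and it misses $a+B_{m+R}$. So rule (ii) applies throughout this box.

Suppose next that no center is within distance $3m$ of $v$. Then rule (i) does not apply in $v+B_m$. The shell contains a box $v'+B_{m/5}$, and this box meets at most one set $I_a$. If $v'+B_{m/10}\subseteq I_a$, we are done. If not, some site of $v'+B_{m/10}$ is outside $I_a$, and by convexity so is one of the closed orthants at that site. Hence the shell contains a cube of side $m/10$ on which rule (iii) applies. The same is true if the box meets no set $I_a$. At most $3^d$ of the boxes $a+B_N$ with $a\in C$ meet this cube, and their faces cut each side of it into at most $3^{d+1}$ intervals. So the cube contains a translate of $B_t$ on which $C\cap(u+B_N)$ does not depend on the site $u$. This is the required box.

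\smallskip
\emph{Step 6: decoding.}
We claim that $v\in P$ if and only if the following three conditions hold in $y$:
\begin{itemize}
\item[(a)] $\mu^1$ occurs at $v$.
\item[(b)] $\mu^1$ occurs at no other site of $v+B_N$.
\item[(c)] $\mu^0$ occurs at no site of $v+B_{3N}$.
\end{itemize}
If $v\in P$, then (a) holds. Step 5 applies at every site of $v+B_{3N}$, because $M\ge20dN$, and it gives (b) and (c).

Conversely, assume (a)--(c). By (c), there is no guard in $v+B_{3N}$. If $v+B_{2N}$ meets $E$, then some $a\in C$ lies in $v+B_{3N}$. It is not a guard, so $v+B_{2N}\subseteq a+B_{5N}\subseteq E$, and Step 5 gives $v\in P$. If $v+B_{2N}$ misses $E$, then by (P3), $y$ agrees on $v+B_{2N-R}$ with a point that has a period $u\in B_N\setminus\{0\}$. Then $\mu^1$ also occurs at $v+u$, contradicting (b). This proves the claim.

Thus $y$ determines $P$, and with it $E$ and the sets $J_a$ and $O_a$. By (P1) it determines $x$ on every $O_a$. Any other site $v$ is at Euclidean distance greater than $M+3dL$ from $P$, so $v+B_{2L}$ misses $E$. By (P3) and the choice of $L$, the pattern $y|_{v+B_L}$ determines $x_v$. Hence $\pi$ is injective.
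\end{proof}

\section{Lower entropy factors}\label{sec:factor}

Theorem \ref{thm:factor} follows from Theorems \ref{thm:structure} and \ref{thm:extend} and the next result.

\begin{theorem}\label{thm:onto}
Let $Y$ be a $\Z^d$-subshift with a filling cocycle $c$, and let $X$ be block gluing with $h(X)>h(Y)$. Suppose that $X$ is an SFT that maps into $Y$, or that $Y$ has a fixed point. Then $X$ factors onto $Y$.
\end{theorem}

\begin{proof}
Let $\pi_0:X\to Y$ be a map, chosen to be constant in the second case, and give $X$ the cocycle $b=\pi_0^*c$. In the second case $b(v,x)$ does not depend on $x$. Let $g$ be the gluing constant of $X$. Lemma \ref{lem:S} gives $S\subseteq X$ with $h(S)>h(Y)$, a point $x^*\in X$ and $k_0$ such that $x^*$ is not $S$-admissible on any cube of side $k_0$. Put $s=k_0+g$.

For large $k\ge2k_0+g$ put $\ell=k+g$, and call $\ell u+[0,k)^d$ the \emph{cell} of index $u\in\Z^d$. Choose the following patterns on $[0,k)^d$:
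\begin{itemize}
\item $\mu$, the restriction of $x^*$.
\item $\mu'$, an $S$-admissible pattern that cannot occur at two distinct sites at distance at most $s$. A large central piece of a point of $S\setminus S_{(s)}$ will do.
\item A set $\cP$ of $S$-admissible patterns that all agree on a boundary layer of a fixed thickness $t_0$, with $\log|\cP|>h(Y)\ell^d$. It exists by the pigeonhole principle.
\end{itemize}
In the first case, take $t_0$ larger than the size of the forbidden patterns of $X$ and the ranges of the functions $b(e_i,\cdot)$. Then exchanging members of $\cP$ in any set of cells keeps a point in $X$. It also preserves $b(v,x)$ for $v\in\ell\Z^d$, since this value can be computed along the lines of the grid $\ell\Z^d$.

Let $t\ge3$ be large and put $n=t\ell>R$. The number of $\tilde Y$-admissible patterns on $[0,n)^d$ is $\exp(h(Y)n^d+o(n^d))$. So there is a surjection $\theta$ from $\cP^{t^d-2}$ onto the set of these patterns. Let $X'_0$ be the set of $x\in X$ that carry $\mu$ in the cells of index $0$ modulo $t$, carry $\mu'$ in the cells of index $e_1$ modulo $t$, and carry members of $\cP$ in all other cells.

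Suppose that $x$ and $\sigma_vx$ both lie in $X'_0$. We claim that $v\in n\Z^d$. If $v$ is within distance $s$ of $n\Z^d$, this follows from the choice of $\mu'$. Otherwise some coordinate $v_i$ is at distance greater than $k_0+g$ from $n\Z$. Then $v+[0,k)^d$ contains a cube of side $k_0$ that lies in a single cell whose $i$-th index is not divisible by $t$. That cell carries an $S$-admissible pattern, while $v+[0,k)^d$ carries $\mu$. This is a contradiction.

So $X'=\bigcup_v\sigma_vX'_0$ is a subshift disjoint from $X_{(R)}$, and each of its points continuously determines a coset of $n\Z^d$. Define a draft on $X'$ as follows. For each $a$ in this coset, read the members of $\cP$ in $a+[0,n)^d$, apply $\theta$, and then apply $f(a)^{-1}$ to get a lifted pattern on $a+[0,n)^d$. On $X_{(R)}$ use the draft $(x,f)\mapsto(\pi_0(x),f)$. Extend these to a draft $q$ on $X$, and let $\pi:X\to Y$ be the map given by Lemma \ref{lem:correct}.

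Let $\tilde y\in\tilde Y$, and fix any $(x,f)\in\tilde X$ with $x\in X'_0$. For each $a\in n\Z^d$ choose members of $\cP$ that $\theta$ sends to the restriction of $f(a)\cdot\tilde y$ to $[0,n)^d$. Let $x'\in X'_0$ carry these patterns. We obtain $x'$ from $x$ by exchanges in the first case, and by block gluing in the second. In both cases the lift $f'$ of $x'$ with $f'(0)=f(0)$ agrees with $f$ on $n\Z^d$. So $q(x',f')=\tilde y$, and the correction leaves this point unchanged. Hence $\pi$ is onto.
\end{proof}

\section{Universal targets and further consequences}\label{sec:examples}

We return to $d=2$. Let $\mathcal F$ be the subshift of all configurations $(s_i,s'_j)_{(i,j)\in\Z^2}$ with $s$ and $s'$ in the Fibonacci substitution shift. It is aperiodic and has zero entropy. Recall from \cite{Me} that a nonempty subshift with the map extension property is a strongly irreducible SFT into which every aperiodic subshift maps. By \cite{PS}, the subshifts with this property are the contractible SFTs. The following contains Theorem \ref{thm:universal}.

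\begin{theorem}\label{thm:split}
Let $Y$ be a strongly irreducible $\Z^2$-SFT with more than one point, with filling cocycle $c:\Z^2\times Y\to\Pi$. The following are equivalent:
\begin{enumerate}
\item The extension $\Pi\to\Z^2$ splits.
\item Every aperiodic subshift of entropy less than $h(Y)$ embeds in $Y$.
\item There is a map $\mathcal F\to Y$.
\item $Y$ has a point fixed by $n\Z^2$ for all large $n$.
\item $Y$ is a factor of a subshift with the map extension property.
\end{enumerate}
\end{theorem}

\begin{proof}
Assume (1). A splitting is a $\Pi$-cocycle on every subshift. So (2) follows from Corollary \ref{cor:aperiodic}. Theorem \ref{thm:extend}, applied to an orbit with stabilizer $n\Z^2$ and $n>R$, gives (4). Let $X$ be the subshift of $k$-colorings in which distinct sites at distance at most $R$ have distinct colors. For large $k$ it has the map extension property \cite[Section 4]{Me} and $h(X)>h(Y)$. Since $X_{(R)}$ is empty, Theorem \ref{thm:factor} gives (5).

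Each of (2) and (5) implies (3). For (2) we use that $h(Y)>0$.

Next, each of (3) and (4) gives a point $y\in Y$ fixed by $n\Z^2$ for some $n\equiv1$ modulo $|K|!$. For (4) this is clear. For (3), let $w$ be a finite Fibonacci word, of length $n$. The word $ww$ occurs in the Fibonacci sequence. So the $n\Z^2$-periodic configuration built from $w$ in both directions is $\mathcal F$-admissible on all squares of side $n$. Since $Y$ is an SFT, for large $n$ the local rule of the map sends this configuration into $Y$. The lengths $n$ are the Fibonacci numbers. These are purely periodic modulo $|K|!$, so infinitely many of them are congruent to $1$.

Given such a point $y$, the elements $c(ne_1,y)$ and $c(ne_2,y)$ commute. Conjugation by any $\gamma\in\Pi$ permutes each fiber of $p$, so $\gamma^{|K|!}$ is central. Choose $\gamma_i\in p^{-1}(e_i)$. Then the elements $c(ne_i,y)\gamma_i^{1-n}$ are commuting lifts of $e_1$ and $e_2$, which proves (1).
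\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:char}]
A factor of a full shift is strongly irreducible and has a fixed point. The converse follows from Theorem \ref{thm:factor}(2).

The support of a finitely dependent process is strongly irreducible. Conversely, let $Y$ be a strongly irreducible SFT with group $\Pi$. Each of the following SFTs is the support of a stationary finitely dependent process:
\begin{itemize}
\item The subshift $Y_\Pi$ of \eqref{eq:YPi}. Choose the values $f(v)\in p^{-1}(v)$ independently and uniformly. The law of $f$ is $\Pi$-invariant, so its increments are stationary.
\item For $u\ne0$, the subshift of $4$-colorings with $x_v\ne x_{v+u}$ for all $v$. Put on the cosets of $\Z u$ independent copies of the stationary $1$-dependent proper $4$-coloring of $\Z$ of Holroyd and Liggett \cite{HL}, which gives positive probability to every proper word.
\item A full shift.
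\end{itemize}
Let $X$ be the product of $Y_\Pi$, the coloring subshifts for $u\in B_R\setminus\{0\}$, and a full shift of entropy greater than $h(Y)$. It is an SFT and the support of a stationary finitely dependent process, so it is strongly irreducible. It has a $\Pi$-cocycle, and $X_{(R)}$ is empty. By Theorem \ref{thm:factor} it factors onto $Y$. The image process is stationary and finitely dependent, and its support is $Y$.
\end{proof}

We end by showing that the one-dimensional condition in Theorem \ref{thm:main} can involve an arbitrary $\Z$-SFT, even when $K$ is trivial. The construction is a variant of an example of Brice\~no and Bustos reported in \cite{Me}.

\begin{example}\label{ex:onedim}
Let $\Sigma\subseteq A^\Z$ be an SFT defined by forbidden words of length two, with $|A|\ge3$. Define $Y\subseteq A^{\Z^2}$ by forbidding each $2\times2$ block whose two rows are the same forbidden word. A pattern without forbidden blocks can be extended one site at a time, by using a symbol different from those directly above and below. So $Y$ has the FEP. Its points of period $e_2$ form a copy of $\Sigma$. Hence a $\Z$-subshift, regarded as a $\Z^2$-subshift with constant columns, embeds in $Y$ if and only if it embeds in $\Sigma$.
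\end{example}

\begin{thebibliography}{99}

\bibitem{Bl} R.~Bland, \emph{An embedding theorem for subshifts over amenable groups with the comparison property}, Ergodic Theory Dynam. Systems \textbf{44} (2024), 3155--3185.

\bibitem{BM} R.~Bland and K.~McGoff, \emph{Homomorphisms from aperiodic subshifts to subshifts with the finite extension property}, arXiv:2410.18795.

\bibitem{Bo} M.~Boyle, \emph{Lower entropy factors of sofic systems}, Ergodic Theory Dynam. Systems \textbf{3} (1983), 541--557.

\bibitem{BPS} M.~Boyle, R.~Pavlov and M.~Schraudner, \emph{Multidimensional sofic shifts without separation and their factors}, Trans. Amer. Math. Soc. \textbf{362} (2010), 4617--4653.

\bibitem{BMP} R.~Brice\~no, K.~McGoff and R.~Pavlov, \emph{Factoring onto $\Z^d$ subshifts with the finite extension property}, Proc. Amer. Math. Soc. \textbf{146} (2018), 5129--5140.

\bibitem{BS} R.~Brown and C.~B. Spencer, \emph{Double groupoids and crossed modules}, Cahiers Topologie G\'eom. Diff\'erentielle \textbf{17} (1976), 343--362.

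\bibitem{CC} T.~Ceccherini-Silberstein and M.~Coornaert, \emph{The Myhill property for strongly irreducible subshifts over amenable groups}, Monatsh. Math. \textbf{165} (2012), 155--172.

\bibitem{CT} N.~Chandgotia and A.~Thorat, \emph{Finitely dependent processes on subshifts}, arXiv:2605.02226.

\bibitem{CL} J.~H. Conway and J.~C. Lagarias, \emph{Tiling with polyominoes and combinatorial group theory}, J. Combin. Theory Ser. A \textbf{53} (1990), 183--208.

\bibitem{DFR} T.~Downarowicz, B.~Frej and P.-P. Romagnoli, \emph{Shearer's inequality and infimum rule for Shannon entropy and topological entropy}, Dynamics and numbers, Contemp. Math. \textbf{669} (2016), 63--75.

\bibitem{GJKS} S.~Gao, S.~Jackson, E.~Krohne and B.~Seward, \emph{Continuous combinatorics of abelian group actions}, arXiv:1803.03872.

\bibitem{GP} W.~Geller and J.~Propp, \emph{The projective fundamental group of a $\Z^2$-shift}, Ergodic Theory Dynam. Systems \textbf{15} (1995), 1091--1118.

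\bibitem{Ho} M.~Hochman, \emph{Irreducibility and periodicity in $\Z^2$ symbolic systems}, Discrete Analysis 2025:17.

\bibitem{HL} A.~E. Holroyd and T.~M. Liggett, \emph{Finitely dependent coloring}, Forum Math. Pi \textbf{4} (2016), e9.

\bibitem{Kr} W.~Krieger, \emph{On the subsystems of topological Markov chains}, Ergodic Theory Dynam. Systems \textbf{2} (1982), 195--202.

\bibitem{L1} S.~J. Lightwood, \emph{Morphisms from non-periodic $\Z^2$-subshifts I. Constructing embeddings from homomorphisms}, Ergodic Theory Dynam. Systems \textbf{23} (2003), 587--609.

\bibitem{L2} S.~J. Lightwood, \emph{Morphisms from non-periodic $\Z^2$ subshifts II. Constructing homomorphisms to square-filling mixing shifts of finite type}, Ergodic Theory Dynam. Systems \textbf{24} (2004), 1227--1260.

\bibitem{Me} T.~Meyerovitch, \emph{An embedding theorem for multidimensional subshifts}, arXiv:2312.05650.

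\bibitem{PS} L.~Poirier and V.~Salo, \emph{Contractible subshifts}, arXiv:2401.16774.

\bibitem{Sc} K.~Schmidt, \emph{The cohomology of higher-dimensional shifts of finite type}, Pacific J. Math. \textbf{170} (1995), 237--269.

\end{thebibliography}
\end{document}
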